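\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\trav}{\mathsf{Traverse}}
\newcommand{\low}{X^{\mathrm{low}}}
\newcommand{\high}{X^{\mathrm{high}}}

\title{Recognizing One-Counter Languages in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A one-counter automaton is a nondeterministic finite automaton with a counter that it can increment, decrement, and test for zero. The languages of these automata form a classical subclass of the context-free languages. Greibach~[RAIRO 1975] showed that each of them can be recognized in $O(n^2)$ time, and to our knowledge the exponent has not been improved since.

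We show that every one-counter language can be recognized deterministically in $O(n\log^2 n)$ time. The dependence on the automaton is polynomial, even with unrestricted $\varepsilon$-transitions. We also compute the edit distance from a string to any fixed one-counter language in $\tilde O(n^{1.5})$ expected time. For real-time automata with $k$ counters we obtain $O(n^k\log^2 n)$ time, and this exponent is optimal under the $k$-orthogonal vectors hypothesis.

We use a tree of dyadic intervals, like the interval tree that Bille, G{\o}rtz, and Jessen~[arXiv 2026] introduced for matching backreferences. We store counter effects in its nodes and move all configurations that are far from zero across a node by convolution. We combine this with a cost-preserving transformation that spreads long sequences of $\varepsilon$-transitions over the input.
\end{abstract}

\section{Introduction}

A \emph{one-counter automaton} (OCA) is a nondeterministic finite automaton together with a nonnegative integer counter, which it may increment, decrement, and test for zero. Equivalently, it is a pushdown automaton with one stack symbol besides the bottom marker. Its language is called a \emph{one-counter language}. One example is the set of balanced strings over one pair of brackets. Another is Subset Sum in unary,
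\[
\{a^{x_1}\#\cdots a^{x_r}\#\,b^t \mid \text{some subsequence of } x_1,\dots,x_r \text{ sums to } t\}.
\]
The second example shows the price of nondeterminism. After $i$ characters the counter may have $\Theta(i)$ possible values, and a direct simulation updates all of them for every character.

Context-free languages in general can be recognized in matrix multiplication time~\cite{Valiant}, and there is evidence that this is optimal~\cite{Lee,ABV}. For one-counter languages, Greibach~\cite{Greibach} gave an $O(n^2)$ bound in 1975, where $n$ is the length of the string. Bit-parallelism saves a logarithmic factor, but we know of no earlier algorithm with an exponent below $2$. Linear time is known for related models whose numeric values advance in lockstep, such as one-clock timed automata~\cite{Grez} and regular expressions with synchronizing counting~\cite{Holik}. In an OCA, different runs move their counters in different directions on the same character.

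The \emph{edit distance} from a string to a language is the least number of insertions, deletions, and substitutions that turn the string into a member of the language. For context-free languages, the cubic bound of Aho and Peterson~\cite{AP} was first improved polynomially by Bringmann et al.~\cite{BGSV}; see also~\cite{CDXZ}. For one-counter languages, dynamic programming over positions and counter values takes quadratic time, and again we know of no earlier polynomial improvement.

In this paper we show that neither problem needs quadratic time, and we determine the exponent of recognition exactly.

\subsection{Setup and Results}

Let $A$ be an OCA of size $m$ (states plus transitions) and let $Q$ be a string of length $n\ge2$. The \emph{one-counter recognition problem} is to decide, for every nonempty prefix of $Q$, whether $A$ accepts it. We work on a word RAM with words of $\Omega(\log(n+m))$ bits, and $\tilde O$ hides polylogarithmic factors.

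\begin{theorem}\label{thm:main}
The one-counter recognition problem can be solved deterministically in $m^{O(1)}n\log^2 n$ time and $m^{O(1)}n$ space. If $A$ has no $\varepsilon$-transitions, the bounds are $O(m^3n\log^2 n)$ time and $O(m^2n)$ space.
\end{theorem}

For a fixed language, Theorem~\ref{thm:main} improves Greibach's bound by a factor $n/\log^2n$. The problem contains Boolean convolution already for a fixed automaton (Section~\ref{sec:lower}). Saving more than one further logarithmic factor would therefore give an $o(n\log n)$ time algorithm for Boolean convolution.

The same tree gives two more results.

\begin{theorem}\label{thm:edit}
For every fixed one-counter language $L$, the edit distance from a string of length $n$ to $L$ can be computed by a Las Vegas algorithm in $\tilde O(n^{1.5})$ expected time.
\end{theorem}

\begin{theorem}\label{thm:multi}
Let $k\ge2$. The language of every fixed nondeterministic real-time $k$-counter automaton can be recognized in $O(n^k\log^2n)$ time. There is one such language for which an $O(n^{k-\epsilon})$ time algorithm, with $0<\epsilon\le1$, would solve $k$-orthogonal vectors for $N$ vectors of dimension $d$ in $N^{k-\epsilon}d^{O(1)}$ time.
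\end{theorem}

Direct simulation of $k$ counters takes $O(n^{k+1})$ time. The $k$-orthogonal vectors hypothesis, in its moderate-dimension form (see, e.g.,~\cite{NNT}), excludes the last running time in Theorem~\ref{thm:multi}. Under this hypothesis, Theorem~\ref{thm:main} does not extend to two counters.

\subsection{Technical Overview}

Bille, G{\o}rtz, and Jessen~\cite{BGJ} match regular expressions with backreferences using an \emph{interval tree}. Its nodes record the behavior of a finite automaton on dyadic intervals of the input. A traversal merges many candidate matches into one state-set and carries that set across the midpoint of a node. In this way the finite-state stretches between backreferences are handled in bulk.

We use the same dyadic tree, with different information in its nodes. An OCA has infinitely many configurations, so we cannot store its behavior explicitly. Suppose, however, that the counter changes by $O(1)$ per character. On an interval of length $\ell$, only $O(\ell)$ counter values can then reach zero. All larger values behave alike up to translation, and a table of $O(\ell)$ possible effects describes them. Our traversal moves the large values across the node by convolution with this table and sends only the small values to the children. Each level of the tree costs convolutions of total length $O(n)$.

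Using convolution away from a boundary and recursion near it is a known technique. It appears in stencil computations~\cite{Ahmad} and is folklore for counting lattice paths below a staircase. Trees of convolutions are also standard for Subset Sum~\cite{KX}.

Two obstacles remain. First, $\varepsilon$-transitions can change the counter by an unbounded amount between two characters, and so can the insertions in an edit sequence. It is classical that one-counter languages do not need unbounded $\varepsilon$-sequences~\cite{GGG}. We need a version that has polynomial size and preserves costs, and we prove one by postponing increments and advancing decrements. Second, edit distance requires $(\min,+)$-convolution in place of Boolean convolution. We show that the tables can be made piecewise monotone without changing the answer, so that the fast algorithms for monotone sequences~\cite{CDXZ,BDP} apply.

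\subsection{Outline}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:tree} describes the tree and its traversal. Section~\ref{sec:prompt} treats automata that need few transitions per character. Section~\ref{sec:general} removes this restriction and proves Theorem~\ref{thm:main}. Sections~\ref{sec:edit} and~\ref{sec:multi} prove Theorems~\ref{thm:edit} and~\ref{thm:multi}.

\section{Preliminaries}\label{sec:prelim}

\subsection{One-Counter Automata}

An OCA $A$ has a set $V$ of states, a start state $\theta$, an accepting state $\phi$, and a set of transitions between states. Each transition reads a character or the empty string $\varepsilon$. It either has an \emph{effect} in $\{-1,0,1\}$ or is a \emph{zero test}, which has effect $0$. It also has a nonnegative integer \emph{cost}. For recognition, all costs are $0$.

The effect and the cost of a path are the sums over its transitions. A path is \emph{test-free} if it contains no zero test. A \emph{configuration} is a pair $(p,c)$ of a state and a counter value $c\ge0$. A path starting in $p$ is a \emph{run} from $(p,c)$ if the counter, updated by the effects, is never negative and is zero at every zero test.

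A run from $(\theta,0)$ to $(\phi,0)$ is \emph{accepting}. We write $A(Q)$ for the least cost of an accepting run that reads $Q$, and $A$ \emph{accepts} $Q$ if $A(Q)<\infty$. Tests for a nonzero counter and acceptance by state alone can be simulated with $\varepsilon$-transitions at a constant factor in size.

Consider a path with effect $\delta$, and let $\mu$ be the least effect of any of its prefixes, including the empty one. The \emph{dip} of the path is $\min(0,\delta)-\mu$. It measures how far the counter falls below the lower of its first and last values.

Fix an integer $B\ge1$. A \emph{hop} is a path of at most $B$ transitions that reads exactly one character. A \emph{$B$-path} is a concatenation of hops, and a \emph{$B$-run} is a run that is a $B$-path. We call $A$ \emph{$B$-prompt} if every nonempty accepted string $Q$ has an accepting $B$-run of cost $A(Q)$. An OCA without $\varepsilon$-transitions is $1$-prompt.

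\subsection{Convolutions}

Our sequences have entries in $\mathbb Z\cup\{\infty\}$ and equal $\infty$ outside their index range. The \emph{convolution} of $f$ and $g$ is $(f\otimes g)(k)=\min_{i+j=k}(f(i)+g(j))$. If all entries are $0$ or $\infty$, this is Boolean convolution, and the fast Fourier transform computes it in $O(t\log t)$ time for length $t$.

In Section~\ref{sec:edit} we use the following result of Bringmann, D\"urr, and Polak, which extends the algorithm of Chi et al.~\cite{CDXZ}.

\begin{lemma}[\cite{BDP}]\label{lem:bdp}
The convolution of two non-increasing sequences of length at most $t$ with entries in $\{0,\dots,M\}$ can be computed by a Las Vegas algorithm in $\tilde O(t\sqrt M)$ expected time.
\end{lemma}

\section{Interval Trees}\label{sec:tree}

Fix an OCA $A$, an integer $B$, and a string $Q=Q[1,n]$. Since we compute an answer for every prefix, we may pad $Q$ until $n$ is a power of two.

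The \emph{interval tree} has one node for each dyadic interval of $Q$, and the children of a node are the two halves of its interval. For a node $v$, let $Q_v$ be its substring and $|v|$ the length of $Q_v$. The node stores a \emph{table} $F_v(p,q,\delta)$, indexed by $p,q\in V$ and integers $\delta$ with $|\delta|\le B|v|$. The table is \emph{valid} if it has the following two properties.
\begin{description}
\item[(V1)] Every test-free $B$-path from $p$ to $q$ that reads $Q_v$ and has effect $\delta$ costs at least $F_v(p,q,\delta)$.
\item[(V2)] If $F_v(p,q,\delta)<\infty$, then some test-free path from $p$ to $q$ reads $Q_v$ and has effect $\delta$, cost at most $F_v(p,q,\delta)$, and dip at most $B|v|$.
\end{description}
The path in (V2) need not be a $B$-path. We use this freedom in Section~\ref{sec:edit}.

\begin{lemma}\label{lem:tables}
A valid table for a leaf can be computed in $O(m^2B^2)$ time. If the left and right children $u$ and $w$ of $v$ have valid tables, then
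\begin{equation}\label{eq:product}
F_v(p,q,\cdot)=\min_{r\in V}\ F_u(p,r,\cdot)\otimes F_w(r,q,\cdot)
\end{equation}
is a valid table for $v$.
\end{lemma}

\begin{proof}
For a leaf we store the least costs of test-free hops, which have dip at most $B$. For each $p$ we find them in $B$ rounds of dynamic programming over the state, the effect, and whether the character has been read. A round takes $O(mB)$ time.

For an internal node, (V1) holds because a $B$-path for $Q_v$ splits into $B$-paths for $Q_u$ and $Q_w$. For (V2), concatenate the paths for two entries that attain the minimum. Let the first have effect $\delta_1\ge-B|v|/2$. Every prefix of the concatenation has effect at least
\[
\min(0,\delta_1,\delta)-B|v|/2\ \ge\ \min(0,\delta)-B|v|. \qedhere
\]
\end{proof}

\subsection{Interval Tree Traversal}

A \emph{cost vector} $X$ assigns a cost or $\infty$ to each configuration. We store it up to the largest counter value with a finite entry, which we call its \emph{height}. The traversal receives a cost vector for the left end of a node and returns one for the right end. It also reports a value $z_i$ at each position $i$ of the node.

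\paragraph{$\trav(v,X)$:}
\begin{description}
\item[Step 1.] Call a configuration \emph{high} if its counter exceeds $2B|v|$, and \emph{low} otherwise. Let $\high$ and $\low$ be the two restrictions of $X$.
\item[Step 2.] Compute $H(q,\cdot)=\min_{p\in V}\high(p,\cdot)\otimes F_v(p,q,\cdot)$ for every $q\in V$.
\item[Step 3.] If $v$ has children $u$ and $w$, let $Z=\trav(w,\trav(u,\low))$. If $v$ is the leaf at position $i$, let $Z(\gamma')$ be the minimum of $\low(\gamma)$ plus the cost of a hop that reads $Q[i]$ and is a run from $\gamma$ to $\gamma'$. In the leaf case, report $z_i=Z(\phi,0)$.
\item[Step 4.] Return the entrywise minimum of $H$ and $Z$.
\end{description}
We start at the root with the vector that is $0$ at $(\theta,0)$ and $\infty$ elsewhere.

\begin{example}
Let $A$ have one state, and let $B=1$. On $b$ the automaton decrements, and on $a$ it either increments or decrements. If $Q_v=ba$, the table is finite for $\delta\in\{-2,0\}$. Suppose $X$ is finite for the counter values $0$, $3$, and $7$. The value $7$ is high, and Step~2 turns it into $5$ and $7$. The children discard $0$ and turn $3$ into $1$ and $3$. Applying the table to $0$ would wrongly have kept that value.
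\end{example}

We begin with correctness.

\begin{lemma}\label{lem:correct}
If $A$ is $B$-prompt and all tables are valid, then $z_i=A(Q[1,i])$ for every $i$.
\end{lemma}

\begin{proof}
Let $Y=\trav(v,X)$. We prove three statements by induction on $|v|$.
\begin{enumerate}
\item[(a)] If $Y(\gamma')<\infty$, there is a run from some $\gamma$ to $\gamma'$ that reads $Q_v$ and whose cost plus $X(\gamma)$ is at most $Y(\gamma')$.
\item[(b)] For every $B$-run from $\gamma$ to $\gamma'$ that reads $Q_v$, its cost plus $X(\gamma)$ is at least $Y(\gamma')$.
\item[(c)] For every position $i$ of $v$, statements (a) and (b) hold for $\gamma'=(\phi,0)$ with $z_i$ in place of $Y(\gamma')$ and with the prefix of $Q_v$ ending at $i$ in place of $Q_v$.
\end{enumerate}

For (a), a finite entry of $H$ comes from a high configuration and a path given by (V2). Every prefix of this path has effect at least $-2B|v|$, so it is a run. A finite entry of $Z$ has the required run by definition at a leaf. At an internal node we concatenate the runs given by the two children.

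For (b), the run has at most $B|v|$ transitions. If $\gamma$ is high, the counter stays positive. The run is then test-free, and (V1) gives the bound for $H$. If $\gamma$ is low, the bound holds for $Z$. This is immediate at a leaf, and otherwise it follows by splitting the run at the midpoint and applying induction twice.

For (c), a $B$-run that reaches counter zero inside $v$ must start in a low configuration. At a leaf, (c) is therefore the definition of $z_i$. If $i$ lies in $u$, we use (c) for $u$. If $i$ lies in $w$, we combine (a) and (b) for $u$ with (c) for $w$.

At the root, (c) places $z_i$ between $A(Q[1,i])$ and the least cost of an accepting $B$-run for $Q[1,i]$. These are equal because $A$ is $B$-prompt.
\end{proof}

Next we bound the work at a node.

\begin{lemma}\label{lem:work}
Computing $F_v$ by Lemma~\ref{lem:tables} and executing the call at $v$, without its recursive calls, takes $O(m^3)$ convolutions of length $O(B|v|)$ and time linear in their total length. A leaf takes $O(m^2B^2)$ additional time. In every convolution, one operand is a sequence $F_x(p,q,\cdot)$, where $x$ is $v$ or a child of $v$.
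\end{lemma}

\begin{proof}
By induction, a call at $v$ increases the height by at most $B|v|$. The left child of $v$ receives a vector of height at most $2B|v|$, so the right child receives one of height at most $\frac52B|v|$. The root receives height $0$. Thus every node $v$ receives height at most $5B|v|$.

Equation~\eqref{eq:product} uses at most $m^3$ convolutions and Step~2 at most $m^2$. At a leaf, Step~3 takes $B$ rounds of dynamic programming over $O(B)$ counter values, which is $O(mB^2)$ time.
\end{proof}

\section{Prompt Automata}\label{sec:prompt}

We first solve the recognition problem for a $B$-prompt automaton, where $B$ is given.

\subsection{Algorithm}

We set all costs to $0$ and store tables and vectors as bit vectors. We build the tables bottom-up by Lemma~\ref{lem:tables} and traverse the tree, computing every convolution by the fast Fourier transform. We accept $Q[1,i]$ exactly if $z_i=0$.

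\subsection{Analysis}

By Lemma~\ref{lem:work}, a node $v$ takes $O(m^3B|v|\log(Bn))$ time, apart from the extra work at the leaves. The lengths $|v|$ sum to $n$ on each of the $O(\log n)$ levels.

The tables consist of $O(m^2n)$ bit vectors with $O(m^2Bn\log n)$ bits in total, so they occupy $O(m^2Bn)$ words. The vectors on the recursion stack shrink geometrically and take $O(mBn)$ space. A convolution needs $O(Bn)$ words of workspace.

\subsection{Correctness}

The tables are valid by Lemma~\ref{lem:tables}, so Lemma~\ref{lem:correct} applies. We have proved the following.

\begin{lemma}\label{lem:promptcase}
For a $B$-prompt OCA, the recognition problem can be solved in $O(m^3Bn\log n\log(Bn)+m^2B^2n)$ time and $O(m^2Bn)$ space.
\end{lemma}

Taking $B=1$ gives the second part of Theorem~\ref{thm:main}.

\section{General One-Counter Automata}\label{sec:general}

We now transform an arbitrary OCA $A$, with costs, into an equivalent prompt OCA $A^+$. If $A$ can repeat an $\varepsilon$-cycle that raises the counter, $A^+$ may remember the cycle and perform the increments later. If the cycle lowers the counter, $A^+$ may perform the decrements in advance, provided that it later visits the cycle.

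\subsection{Algorithm}

\paragraph{Pumps}
A \emph{pump} is a pair $\lambda=(p,d)$ with $d\ne0$ such that some test-free path from $p$ to $p$ reads $\varepsilon$ and has at most $m$ transitions, effect $d$, and dip $0$. We call $p$ the \emph{base} and $d$ the effect of $\lambda$. We fix a cheapest such path, and its cost is the cost of $\lambda$. This path is a run from $(p,c)$ whenever $c\ge0$ and $c+d\ge0$. There are at most $m^2$ positive pumps and at most $m^2$ negative pumps.

\paragraph{The automaton $A^+$}
Its states are triples $(p,\lambda^+,\lambda^-)$. Here $p\in V$, while $\lambda^+$ is a positive pump or $\bot$, and $\lambda^-$ is a negative pump or $\bot$. The start state is $(\theta,\bot,\bot)$ and the accepting state is $(\phi,\bot,\bot)$. There are four kinds of moves.
\begin{description}
\item[Simulate.] Take a transition of $A$ and keep $\lambda^+$ and $\lambda^-$. A zero test is allowed only if $\lambda^+=\lambda^-=\bot$.
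\item[Remember.] Set $\lambda^+$ to $\bot$ or to a positive pump based at the current state.
\item[Promise.] If $\lambda^-=\bot$, set it to any negative pump. If $\lambda^-$ is based at the current state, set it to $\bot$.
\item[Use.] Add the effect of $\lambda^+$ or of $\lambda^-$ to the counter and pay its cost.
\end{description}
Remember and Promise moves are $\varepsilon$-transitions with effect and cost $0$. A Use move is a chain of at most $m$ increments or at most $m$ decrements, which reads $\varepsilon$ and passes through fresh states. We run the algorithm of Section~\ref{sec:prompt} on $A^+$, with the value of $B$ from Lemma~\ref{lem:complete} below.

\subsection{Analysis}

For each pair $(p,d)$, dynamic programming over the length, the state, and the effect finds a cheapest path whose prefixes all have effect at least $\min(0,d)$. Hence $A^+$ has size $m^{O(1)}$ and can be built in $m^{O(1)}$ time. Since $B=m^{O(1)}$, Lemma~\ref{lem:promptcase} gives $m^{O(1)}n\log^2n$ time and $m^{O(1)}n$ space.

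\subsection{Correctness}

\begin{lemma}\label{lem:sound}
For every string $Q$ we have $A(Q)\le A^+(Q)$.
\end{lemma}

\begin{proof}
Take an accepting run of $A^+$. Every use of a positive pump is preceded by a visit to its base, with no zero test in between. Every use of a negative pump is followed by such a visit.

One use at a time, delete the use and insert the path of the pump at that visit. This only raises the counter between the two places and leaves it unchanged elsewhere. The inserted path is a run because its dip is $0$. After dropping the Remember and Promise moves, we have an accepting run of $A$ with the same cost.
\end{proof}

For the converse we need to turn cycles into pumps.

\begin{lemma}\label{lem:rotate}
Every simple test-free cycle of $\varepsilon$-transitions with effect $d\ne0$ contains a state $p$ such that $(p,d)$ is a pump that costs no more than the cycle.
\end{lemma}

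\begin{proof}
Let $h_0,h_1,\dots$ be the effects of the prefixes, and start the cycle at a position $j$ that minimizes $h_j$. The new prefixes have effects $h_i-h_j\ge0$ or $d+h_i-h_j\ge d$, so the dip is $0$.
\end{proof}

\begin{lemma}\label{lem:complete}
There is a $B=O(m^9)$ such that, for every nonempty string $Q$ accepted by $A$, the automaton $A^+$ has an accepting $B$-run for $Q$ of cost at most $A(Q)$.
\end{lemma}

\begin{proof}
Take a cheapest accepting run of $A$ with as few transitions as possible. A \emph{gap} is a maximal part of the run that reads $\varepsilon$. No configuration repeats within a gap, so a gap contains at most $m$ zero tests. Removing the zero tests cuts the run into test-free \emph{excursions}, each from counter $0$ to counter $0$. We transform each excursion separately.

A \emph{schedule} consists of a test-free path through states $p_0,\dots,p_\ell$, called the \emph{skeleton}, and a multiset of pump \emph{uses} at each point $i\in\{0,\dots,\ell\}$. Its cost is the cost of the skeleton plus that of the uses. The \emph{arrival value} $x_i$ is the total effect of the first $i$ transitions and of the uses at points before $i$. The \emph{departure value} $y_i$ is $x_i$ plus the effect of the uses at $i$. The schedule is \emph{legal} if
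\begin{itemize}
\item all $x_i$ and $y_i$ are nonnegative, and $y_\ell=0$;
\item every positive use at $i$ has its base among $p_0,\dots,p_i$;
\item every negative use at $i$ has its base among $p_i,\dots,p_\ell$.
\end{itemize}
Moving positive effect to an earlier point, or negative effect to a later point, decreases no $x_i$ or $y_i$.

\paragraph{Step 1: A short skeleton.}
Consider a maximal stretch of $\varepsilon$-transitions in the excursion. Mark the first and the last visit of every state in the stretch. The marks cut it into fewer than $2m$ segments. From each segment, delete simple cycles until fewer than $m$ transitions remain.

A state on a deleted cycle is visited strictly before the end of the segment and strictly after its start. No mark lies strictly inside the segment. So this state has a marked visit at or before the start, and one at or after the end.

Discard the cycles with effect $0$. By Lemma~\ref{lem:rotate}, replace every other cycle by a pump use. Put it at the start of the segment if it is positive and at the end if it is negative. The counter before and after each remaining transition is at least what it was originally.

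Doing this for all stretches gives a legal schedule that costs no more than the excursion. Each gap now contains $O(m^3)$ skeleton points, counted over all excursions.

\paragraph{Step 2: Few uses per point.}
Among the legal schedules with this skeleton and no larger cost, choose one with the fewest uses. Subject to that, minimize the sum of $\ell-i$ over the positive uses plus the sum of $i$ over the negative uses, where $i$ is the point of the use. We claim that every point has fewer than $3m$ uses.

Suppose that point $i$ has a positive use and $y_i>m$. Then $i<\ell$ and $x_{i+1}\ge m$. Moving the use to $i+1$ lowers only $y_i$ and $x_{i+1}$, each by at most $m$. The schedule stays legal, which contradicts our choice. Hence a positive use at $i$ implies $y_i\le m$. Symmetrically, a negative use at $i$ implies $x_i\le m$.

If all uses at $i$ have the same sign, there are at most $|y_i-x_i|\le m$ of them. Otherwise $x_i,y_i\in[0,m]$. Starting from $x_i$, add the uses one by one. Take a positive use when the current value is at most $y_i$, and a negative use otherwise. While uses remain, one of the required sign exists, since the final value is $y_i$.

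All values in this process lie in $(-m,2m]$. With $3m$ or more uses, some value repeats, so a nonempty set of uses at $i$ has total effect $0$. Deleting it contradicts our choice. This proves the claim.

\paragraph{Step 3: One pump of each sign at a time.}
Order the pumps by cost divided by absolute effect, breaking ties in a fixed way. The \emph{best positive pump} at $i$ is the first positive pump with its base among $p_0,\dots,p_i$. The \emph{best negative pump} at $i$ is the first negative pump with its base among $p_i,\dots,p_\ell$.

The points where a best positive pump exists form at most $m^2$ intervals on which it is constant. Take one such interval, with best pump $\lambda$ of effect $d$. Take another positive pump $\lambda'$, of effect $d'$. Divide the uses of $\lambda'$ in the interval into groups of $d$, leaving fewer than $m$ uses over. Replace each group by $d'$ uses of $\lambda$ at the earliest point of the group.

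This preserves the total effect, moves positive effect only to earlier points, and does not increase the cost. We do it for all intervals and all $\lambda'$. Fewer than $m^5$ uses are left over in total, and we move each of them back to a visit of its base.

We treat the negative uses symmetrically. Replacements go to the latest point of their group, and leftover uses move forward to a visit of their base. The schedule remains legal. Every point now has at most $3m^2$ uses of its best pumps, and at most $2m^5$ leftover uses, which are based at that point.

\paragraph{Step 4: A run of $A^+$.}
The automaton follows the skeleton and holds the best pumps of the current point in $\lambda^+$ and $\lambda^-$, with $\bot$ where none exists. This is possible for the following reasons. The best positive pump changes only on arrival at the base of the new pump. The best negative pump changes only after the last visit to the base of the old pump. At point $\ell$ both can be set to $\bot$, so the next zero test, or acceptance, is allowed.

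At each point, $A^+$ performs all positive uses and then all negative uses. It executes uses of best pumps by Use moves, and leftover uses by simulating the path of the pump. The counter stays at least $\min(x_i,y_i)\ge0$.

A point takes $O(m^6)$ transitions, so a gap takes $O(m^9)$. Attach each gap to the next character, and the final gap to the last character. This gives an accepting $B$-run with $B=O(m^9)$.
\end{proof}

Lemmas~\ref{lem:sound} and~\ref{lem:complete} combine as follows.

\begin{lemma}\label{lem:equiv}
The automaton $A^+$ is $B$-prompt for some $B=O(m^9)$, and $A^+(Q)=A(Q)$ for every nonempty string $Q$.
\end{lemma}

With the analysis above, this completes the proof of Theorem~\ref{thm:main}.

\section{Edit Distance}\label{sec:edit}

Fix an OCA for the language $L$ over a fixed alphabet. Constants in this section may depend on it.

\subsection{Algorithm}

\paragraph{Preprocessing}
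We give the original transitions cost $0$. For each transition that reads a character, we add copies of cost $1$ that read $\varepsilon$ or any other character. At each state we add loops of effect $0$ and cost $1$ that read $\varepsilon$ or any character. Call the result $A$.

An accepting run of $A$ on $Q$ describes a string in $L$ and an alignment of that string with $Q$. Conversely, every such alignment gives a run of the same cost. Hence $A(Q)$ is the edit distance from $Q$ to $L$.

Let $G=A^+$, with $B$ from Lemma~\ref{lem:equiv}. Every transition of $A$ other than a zero test has a \emph{twin}: an $\varepsilon$-transition, not a zero test, with the same endpoints and effect. The same holds in $G$, since Simulate moves inherit their twins and all other moves already read $\varepsilon$. Let $s$ be the number of states of $G$ and $W$ its largest cost. Put $P=s!$ and $C=PsW$.

\paragraph{Building and traversing the tree}
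We build the tables for $G$ bottom-up by Lemma~\ref{lem:tables}, but we \emph{smooth} each table as soon as it is computed. That is, for all $p,q$ and for $\delta=s,s+1,\dots,B|v|-P$ in this order, we set
\begin{align*}
F_v(p,q,\delta+P)&\gets\min\{F_v(p,q,\delta+P),\ F_v(p,q,\delta)+C\},\\
F_v(p,q,-\delta-P)&\gets\min\{F_v(p,q,-\delta-P),\ F_v(p,q,-\delta)+C\}.
\end{align*}
We then traverse the tree and output the value reported at the last position of the unpadded string.

\subsection{Analysis}

The cost vectors in the traversal need not be monotone or have small entries. We therefore need a form of Lemma~\ref{lem:bdp} in which one operand is arbitrary. A related reduction appears in~\cite{BDP}.

\begin{lemma}\label{lem:onesided}
Let $f$ and $g$ have length at most $N$. If $g$ is non-increasing with entries in $\{0,\dots,M\}$, then $f\otimes g$ can be computed in $\tilde O(N\sqrt M)$ expected time.
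\end{lemma}

\begin{proof}
Let $g$ be indexed by $0,\dots,K$. For each $k$ we need the minimum of $f(i)+g(k-i)$ over the band of pairs $(i,k)$ with $0\le k-i\le K$. Partition the band, inside a grid of side $O(N)$, into maximal dyadic squares. The parent of each such square is crossed by one of the two boundary lines of the band. So there are $O(N/t)$ squares of each side length $t$.

Consider a square $I\times J$ and let $\mu=\min_{i\in I}f(i)$. We skip the square if $\mu=\infty$. Otherwise we make two changes to $f$ on $I$, neither of which alters $\min_{i\in I}(f(i)+g(k-i))$ for any $k\in J$.

First, we cap $f$ at $\mu+M$. A capped entry contributes at least $\mu+M$, while an entry equal to $\mu$ contributes at most that. Second, we replace $f$ by its prefix minima. This is harmless because $i'\le i$ implies $g(k-i')\le g(k-i)$.

Now $f-\mu$ on $I$ and $g$ on the differences $J-I$ satisfy Lemma~\ref{lem:bdp}. The square takes $\tilde O(t\sqrt M)$ expected time. Summing over the squares of all $O(\log N)$ side lengths proves the lemma.
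\end{proof}

Let $M_v$ be the largest finite entry of $F_v$, or $0$ if there is none. We have $M_v=O(1)$ at the leaves and $M_v\le M_u+M_w+CB|v|$ elsewhere. Thus $M_v=O(|v|\log(2|v|))$.

By Lemma~\ref{lem:work}, each convolution at $v$ has the form $f\otimes F$, where $F$ is a sequence from a smoothed table of $v$ or a child. We handle the $O(1)$ entries $F(\delta)$ with $|\delta|<s$ directly.

For each $\delta_0\in[s,s+P)$, smoothing ensures that
\[
g(j)=F(\delta_0+jP)-jC\qquad(j\ge0)
\]
is non-increasing on its index range. Its infinite entries form a prefix, which we drop. The remaining entries lie in a range of size $\tilde O(|v|)$, which we shift to start at $0$. For each $\rho\in[0,P)$, let $f_\rho(i)=f(\rho+iP)-iC$. These two residue classes contribute $(f_\rho\otimes g)(k)+kC$ at index $\rho+\delta_0+kP$. The entries with $\delta\le-s$ are handled in the same way after negating all indices.

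A node $v$ therefore needs $O(1)$ calls to Lemma~\ref{lem:onesided} and $\tilde O(|v|^{1.5})$ expected time. Over the whole tree this sums to $\tilde O(n^{1.5})$.

\subsection{Correctness}

\begin{lemma}\label{lem:smooth}
Smoothing a valid table gives a valid table.
\end{lemma}

\begin{proof}
Entries only decrease, so (V1) is preserved. For (V2), consider a test-free path in $G$ with effect $\delta\ge s$. It decomposes into a simple path, whose effect is less than $s$, and simple cycles. One of the cycles thus has an effect $d$ with $1\le d\le s$.

Replace the transitions of this cycle by their twins and rotate it as in Lemma~\ref{lem:rotate}. We get an $\varepsilon$-cycle of dip $0$ at a state that the path visits. Insert $P/d$ copies of it there. The new path reads the same string, has effect $\delta+P$, and costs at most $C$ more. Its least prefix effect has not decreased, so its dip has not increased.

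For $\delta\le-s$ we insert a negative cycle in the same way. The least prefix effect decreases by at most $P$, while $\min(0,\delta)$ decreases by exactly $P$. Again the dip does not increase. Hence every update preserves (V2).
\end{proof}

By Lemmas~\ref{lem:tables} and~\ref{lem:smooth}, all tables are valid. By Lemmas~\ref{lem:correct} and~\ref{lem:equiv}, the output is $G(Q)=A(Q)$. This proves Theorem~\ref{thm:edit}.

\section{Several Counters and Lower Bounds}\label{sec:multi}

In a \emph{real-time $k$-counter automaton}, every transition reads one character. For each of the $k$ counters, it either tests for zero or adds a number from $\{-1,0,1\}$. Counters are nonnegative, and an accepting run starts and ends with all of them at zero. We regard the automaton as fixed.

\subsection{Algorithm and Analysis}

We use $B=1$. The table $F_v(p,q,\cdot)$ is now the exact set of effects in $[-|v|,|v|]^k$ of test-free paths from $p$ to $q$ that read $Q_v$. It satisfies~\eqref{eq:product} with $k$-dimensional Boolean convolution. A configuration is high if all its counters exceed $2|v|$, and low otherwise.

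From a high configuration, the runs that read $Q_v$ are exactly the test-free paths, and no counter reaches zero. So the proof of Lemma~\ref{lem:correct} carries over.

All counters are at most $n$. As in Lemma~\ref{lem:work}, every configuration passed to $v$ has some counter at most $5|v|$. These configurations lie in $k$ boxes of volume $O(|v|n^{k-1})$, and we store one bit array per box and state. Adding an effect from $F_v$ enlarges a box by a constant factor. Flattening the padded boxes to one dimension thus gives $O(|v|n^{k-1}\log n)$ time per convolution. Summing over the tree gives $O(n^k\log^2n)$.

\subsection{Lower Bounds}\label{sec:lower}

\paragraph{Orthogonal vectors}
We are given $k$ lists of $N$ vectors in $\{0,1\}^d$. We must decide whether one can choose a vector from each list so that, in every coordinate, some chosen vector is $0$. We build a string of blocks divided by separators.

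The string begins with $k$ blocks of $N-1$ blanks. On the $i$th block, the automaton raises counter $i$ to a guessed value $j_i-1\in[0,N-1]$. This selects vector $j_i$ of list $i$. Then, for every coordinate $h$ and for $i=1,\dots,k$, the string has two blocks of length $N$. The first contains coordinate $h$ of all vectors of list $i$, and the second contains blanks.

On each of these two blocks, the automaton decrements counter $i$ on a prefix, tests it for zero on the next character, and increments it on the rest. If the counter starts at $c$, the test must occur at position $c+1$, and the counter ends at $N-1-c$. In the first block the automaton therefore finds the bit of vector $j_i$, and the second block restores the counter.

The finite control checks that, for each $h$, one of the $k$ bits found is $0$. Finally, $k$ blocks of blanks let the automaton empty the counters. The automaton depends only on $k$, the string has length $O(Nd)$, and it is accepted exactly if a solution exists. This completes the proof of Theorem~\ref{thm:multi}.

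\paragraph{Boolean convolution}
Let $S,T\subseteq\{0,\dots,N-1\}$ have characteristic strings $\sigma$ and $\tau$, and consider the string $\sigma\#\tau\#a^{2N}$. A fixed OCA increments on the characters of $\sigma$ before a guessed $1$, does the same on $\tau$, and decrements on every $a$. It accepts the prefix $\sigma\#\tau\#a^j$ exactly if $j\in S+T$. One instance of the recognition problem of length $O(N)$ thus computes the Boolean convolution of $S$ and $T$.

\end{document}
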